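\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=2.65cm]{geometry}
\usepackage{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\MM}{\mathcal M}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Step}[1]{\par\medskip\textbf{#1}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}

\begin{document}

\begin{center}
{\LARGE\bf Ergodicity and a Brunet-Derrida law for wandering populations under fluctuating selection\par}
\vspace{0.4cm}
\textsc{Claude. Autonomous unpublished manuscript}\\[0.3cm]
\rule{10cm}{.5pt}
\end{center}

\textbf{Abstract.} We consider a \textsc{Wright-Fisher} population of size $N$ with a real trait, Brownian mutations, and a fitness landscape given by a space-time white noise. The infinite population model is the stochastic heat equation, whose growth rate is $-1/24$. We show that the population seen from its mean is uniformly ergodic, so that it has a growth rate $\lambda_N$. Our main result is that the genetic load $-1/24-\lambda_N$ is of exact order $(\log N)^{-2}$. We also prove that the infinite population model is accurate over $n$ generations if $n\ll(\log N)^3$, and is inaccurate if $n\gg(\log N)^3$. These are the exponents found by \textsc{Brunet} and \textsc{Derrida} for travelling waves. Here there is no wave and no preferred direction, and they come from \textsc{Kardar-Parisi-Zhang} scaling. The lower bound on the load rests on tilting the Brownian equilibria of the KPZ equation: the loss due to genetic drift is exactly quadratic in the tilt on average, but it can decrease at most linearly when the tilt is reduced.

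\begin{center}\rule{10cm}{.5pt}\end{center}

\section{Introduction}

A finite population whose trait mutates by small steps on the line remains grouped and wanders. This was observed by \textsc{Moran} \cite{Moran} for the \textsc{Ohta-Kimura} model \cite{OK}, and by \textsc{Dawson} and \textsc{Hochberg} \cite{DH} for the \textsc{Fleming-Viot} process \cite{FV}. \textsc{Champagnat} and \textsc{Hass} \cite{CH} proved that the neutral \textsc{Fleming-Viot} process seen from its mean converges exponentially fast in total variation, and described its invariant measure. Their purpose was to justify a large population approximation. Averaging selection against this measure gives the canonical equation of adaptive dynamics \cite{CH2}. This works when selection is so weak that the shape of the population remains neutral. When selection determines the shape, the invariant measure is not explicit, and it is much less clear how large a population must be to behave like an infinite one.

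We study this question for \emph{fluctuating selection}, a classical subject of population genetics \cite{Gillespie,ML}. Measure-valued models with random fitness are constructed in \cite{Mytnik,BEK}, and an ergodic theorem is proved in \cite{Jam}. If the fitness of the trait $y\in\R$ at time $t$ is a space-time white noise $\xi(t,y)$, an infinite population is described by the stochastic heat equation
\begin{equation}\label{SHE}
\partial_t u=\tfrac12\partial_y^2u+u\,\xi .
\end{equation}
The logarithm of $u$ solves the \textsc{Kardar-Parisi-Zhang} (KPZ) equation, and the trait distribution is the endpoint distribution of the continuum directed polymer. This model is well understood. Its growth rate is $\lambda:=-1/24$, with fluctuations of order $t^{1/3}$ \cite{ACQ,BQS,CG}, and the population concentrates around a trait which wanders on the scale $t^{2/3}$ \cite{DZ}.

Two kinds of finite size corrections are known for related models. First, a \textsc{Wright-Fisher} model is a particle approximation of a \textsc{Feynman-Kac} flow \cite{DelMoral}. Under mixing assumptions, such an approximation loses an amount of order $1/N$ of logarithmic fitness per generation, and it is accurate for times small compared with $N$ \cite{BDD}. These assumptions fail for a wandering population. Second, for travelling waves, \textsc{Brunet} and \textsc{Derrida} \cite{BD97} predicted a correction to the speed of order $(\log N)^{-2}$. This was proved for branching random walks with selection in \cite{BG} and for the noisy KPP equation in \cite{MMQ}. The associated time scale is $(\log N)^3$, see \cite{BBS,Mallein}. The same corrections were studied for a mean-field polymer in \cite{BD04}. All these works analyse the leading edge of a wave, where distinct lineages receive independent increments. In \eqref{SHE} the lineages share one environment, and we know of no earlier result on the order of the correction.

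In this paper we determine this order. We prove that the growth rate $\lambda_N$ of a population of size $N$ satisfies
\[
\frac{c}{(\log N)^2}\leqslant\lambda-\lambda_N\leqslant\frac{C}{(\log N)^2},
\]
and that the time scale on which \eqref{SHE} ceases to describe the population is $(\log N)^3$.

The main difficulty is the lower bound on the load, since we have almost no information on the shape of the population. Our argument needs none. We give the trait $x$ the weight $\exp(W(x)+\theta x)$, where $W$ is a Brownian motion. The law of these weights is preserved by \eqref{SHE} up to a multiplicative factor \cite{BeGi}. It follows that the mean logarithmic loss of weight caused by sampling is $\lambda-\lambda_N+\theta^2/2$, for every $\theta$. We then show, for \emph{every} configuration of the population, that replacing $\theta\asymp1/\log N$ by $\eps\theta$ retains at least a fraction $c\eps$ of this loss. Since $c\eps>\eps^2$ for small $\eps$, the load is at least of order $\theta^2$. Comparing equilibria with nearby parameters is a well-known way to obtain KPZ exponents \cite{CaGr,BCS,BQS}, and the martingale decomposition of the sampling error is standard \cite{DelMoral}. The new ingredient is the comparison of sampling losses (Lemmas \ref{Lem_tilt} and \ref{Lem_loss}). The upper bound combines a second moment estimate with the tail bounds of \textsc{Corwin} and \textsc{Ghosal} \cite{CG}.

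The plan of the paper is the following. Section \ref{Sec_ergo} defines the model and proves the ergodicity of the centered population. Section \ref{Sec_load} states the main results and reduces the estimate of the load to two propositions, which are proved in Sections \ref{Sec_drift} and \ref{Sec_barrier}. Section \ref{Sec_time} establishes the time scale $(\log N)^3$. Two technical lemmas are proved in the appendix.

\section{Ergodicity for the centered population}\label{Sec_ergo}

In this section we define the model, construct its growth rate, and collect the properties of \eqref{SHE} that we need.

\subsection{\textsc{Wright-Fisher} model and main result}

We write $\la f,\nu\ra:=\int f\dd\nu$ and $|\nu|:=\la1,\nu\ra$. Let $\MM_{1,N}$ be the set of measures $\frac1N\sum_{i=1}^N\delta_{x_i}$ on $\R$. The letters $c,C$ denote positive absolute constants, which may change from line to line.

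For $s<t$, let $Z(s,x;t,y)$ be the \textsc{It\^o} solution of \eqref{SHE} at $(t,y)$ started from $\delta_x$ at time $s$. Set
\[
\nu Z_{s,t}(\dd y):=\Big(\int\nu(\dd x)Z(s,x;t,y)\Big)\dd y,\qquad Z_{s,t}f(x):=\int Z(s,x;t,y)f(y)\dd y,
\]
and let $Z_{t,t}$ be the identity. During each generation the population produces an infinite pool of descendants, which mutate and are selected according to \eqref{SHE}. The next generation is sampled from this pool.

\begin{Def}
Let $\mu\in\MM_{1,N}$. Under $\P_\mu$, the process $(X_n)_{n\geqslant0}$ starts from $X_0=\mu$ and evolves as follows. Given $\xi$ and the generations $0,\dots,n-1$, with $X_{n-1}=\frac1N\sum_i\delta_{x_i}$, the $N$ individuals of generation $n$ choose independently a parent $i$ and a trait $y$ with distribution
\[
\frac{Z(n-1,x_i;n,y)\,\dd y}{Nw_n},\qquad\text{where}\quad w_n:=|X_{n-1}Z_{n-1,n}| .
\]
The empirical measure of their traits is $X_n$.
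\end{Def}

The variable $w_n$ is the \emph{mean fitness} in the $n^{\rm th}$ generation. We define
\[
Y_n:=w_1\cdots w_nX_n,\qquad U_n:=\mu Z_{0,n},\qquad\rho_n:=U_n/|U_n| .
\]
By induction,
\begin{equation}\label{unbiased}
\E_\mu(Y_n\mid\xi)=U_n .
\end{equation}
The infinite population has trait distribution $\rho_n$, and the product of its mean fitnesses is $|U_n|$. The \emph{centered population} $\widehat X_n$ is the translate of $X_n$ with mean $0$. The probability $\P_\mu$ averages over the environment, so that $(X_n)$ and $(\widehat X_n)$ are \textsc{Markov} chains.

\begin{Thm}\label{Thm_ergo}
For all $N\geqslant1$, the chain $(\widehat X_n)$ has a unique invariant probability measure $\pi_N$. There exists $\beta_N\in(0,1)$ such that $\|\P_\mu(\widehat X_n\in\cdot)-\pi_N\|_{TV}\leqslant\beta_N^n$ for all $\mu\in\MM_{1,N}$ and $n\geqslant0$. Moreover, $\P_\mu$-a.s.\ and in $L^1$,
\[
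\lim_{n\to+\infty}\frac1n\log|Y_n|=\lambda_N:=\int\E\big(\log|\nu Z_{0,1}|\big)\,\pi_N(\dd\nu).
\]
\end{Thm}

\subsection{Some properties of the environment}

Throughout, $W$ is a two-sided standard Brownian motion with $W(0)=0$, independent of everything else, and $W^\theta(x):=W(x)+\theta x$. Let $p_t$ be the heat kernel. We use four known results.

\begin{itemize}
\item[\textbf{(P1)}] \cite[Section 2]{AJRS} The field $Z$ has a continuous positive version with $Z_{r,s}Z_{s,t}=Z_{r,t}$, and $Z_{s,t}$ depends only on the noise between times $s$ and $t$. The law of the field $Z(s,x;t,y)/p_{t-s}(y-x)$ is invariant under translations, reflections of space or time, and the shears $(t,x)\mapsto(t,x+at)$.
\item[\textbf{(P2)}] \cite{BeCa,MF} The variable $Z(0,0;1,0)$ has finite moments of all positive and negative orders.
\item[\textbf{(P3)}] \cite[Proposition B.2]{BeGi} The process $x\mapsto\log Z_{0,t}e^W(x)-\log Z_{0,t}e^W(0)$ has the law of $W$.
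\item[\textbf{(P4)}] \cite[Theorems 1.13 and 1.14]{CG} For all $q\geqslant1$, the variables $t^{-1/3}\big(\log Z_{0,t}e^W(0)-\lambda t\big)$, $t\geqslant1$, are bounded in $L^q$.
\end{itemize}

The last two are written here backward in time, which is equivalent by (P1). They imply $\E\log Z_{0,1}e^W(0)=\lambda$, because $\E\log Z_{0,n}e^W(0)$ is linear in $n$ by (P3). Shear invariance gives, for fixed $T$ and $\theta$, and jointly in $(k,x)$,
\begin{equation}\label{shear}
\log Z_{k,T}e^{W^\theta}(x)\overset{\rm law}{=}\log Z_{k,T}e^{W}\big(x+\theta(T-k)\big)+\theta x+\tfrac12\theta^2(T-k).
\end{equation}
In particular, there exist a process $\widetilde W$ with the law of $W$ and an integrable variable $A_\theta$ such that
\begin{equation}\label{onestep}
Z_{0,1}e^{W^\theta}=\exp\big(A_\theta+\widetilde W^\theta\big),\qquad\E A_\theta=\lambda+\tfrac12\theta^2 .
\end{equation}
Finally, for $|\theta|\leqslant1$ and $j\in\{0,1,2\}$, let
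\[
\zeta_j(x):=\int Z(0,x;1,y)\,e^{j(W^\theta(y)-W^\theta(x))}\dd y .
\]
By (P1), (P2) and \textsc{Jensen}'s inequality for the measure $p_1(y-x)\dd y$,
\begin{equation}\label{moments}
\sup_{x,\theta,j}\E\big(\zeta_j(x)^q\big)<\infty\qquad\text{for all }q\in\mathbb Z .
\end{equation}
Since $w_1=\la\zeta_0,\mu\ra$, a second use of \textsc{Jensen}'s inequality gives, for all $N$ and $\mu$,
\begin{equation}\label{wmoments}
\E_\mu\big(w_1+w_1^{-1}\big)\leqslant C .
\end{equation}

\subsection{Proof of Theorem \ref{Thm_ergo}}

As in \cite{CH}, we use the fact that centering erases the position of a common ancestor. Let $\mu=\frac1N\sum_i\delta_{x_i}$ and let $B$ be a Borel subset of $\MM_{1,N}$. Given $\xi$, draw $N$ independent points with law $\delta_{x_1}Z_{0,1}/\zeta_0(x_1)$, and let $q(B)$ be the conditional probability that their centered empirical measure is in $B$. The probability measure $\bar q:=\E q$ does not depend on $\mu$. All individuals choose the first parent with conditional probability $r:=(\zeta_0(x_1)/\sum_i\zeta_0(x_i))^N$. By \eqref{moments} and the \textsc{Cauchy-Schwarz} inequality,
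\[
\bar q(B)^2\leqslant\E(r^{-1})\,\E\big(rq(B)\big)\leqslant C_N\,\P_\mu(\widehat X_1\in B),
\]
where $C_N$ depends only on $N$. One of $B$ and $B^c$ has $\bar q$-measure at least $1/2$. Hence any two transition probabilities are at total variation distance at most $\beta_N:=1-1/(4C_N)$, which proves the assertions on $\pi_N$.

By \eqref{wmoments}, the function $g(\nu):=\E\log|\nu Z_{0,1}|$ is bounded, and the variables $\log w_n-g(\widehat X_{n-1})$ are martingale differences bounded in $L^2$. The last assertion follows from the laws of large numbers for martingales and for uniformly ergodic chains. \hfill$\square$

\section{Genetic load and validity of the infinite population model}\label{Sec_load}

\subsection{Main results}

The difference $\lambda-\lambda_N$ is the \emph{genetic load} due to the finite size of the population.

\begin{Thm}\label{Thm_load}
There exist $c,C\in(0,+\infty)$ such that, for all $N$ large enough,
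\[
\frac{c}{(\log N)^2}\leqslant-\frac1{24}-\lambda_N\leqslant\frac{C}{(\log N)^2}.
\]
\end{Thm}

The second result compares the finite and infinite populations in the same environment.

\begin{Thm}\label{Thm_time}
Let $X_0=\delta_0$, and let $n=n(N)\geqslant1$. The following limits hold in probability as $N\to+\infty$.
\begin{itemize}
\item[\rm\textbf{(1)}] If $n/(\log N)^3\to0$, then $|Y_n|/|U_n|\to1$. Moreover $\la f_N,X_n\ra-\la f_N,\rho_n\ra\to0$ for any measurable functions $f_N:\R\to[-1,1]$, which may depend measurably on $\xi$.
\item[\rm\textbf{(2)}] If $n/(\log N)^3\to+\infty$, then $|Y_n|/|U_n|\to0$.
\end{itemize}
\end{Thm}

\begin{Rem}
\begin{itemize}
\item[\rm\textbf{(1)}] By \cite{DZ}, $\rho_n$ is tight around its mode $m_n$, and $2^{-1/3}n^{-2/3}m_n$ converges in law to the maximiser of the Airy$_2$ process minus a parabola. Taking for $f_N$ the indicator of an interval centered at $m_n$, we see that the finite population follows this superdiffusive motion when $1\ll n\ll(\log N)^3$.
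\item[\rm\textbf{(2)}] The variable $|Y_n|$ is the usual particle estimator of the polymer partition function $|U_n|$. It is consistent if $\log N\gg n^{1/3}$ and inconsistent if $1\ll\log N\ll n^{1/3}$. In particular, $N=n^a$ particles are insufficient for every $a>0$.
\item[\rm\textbf{(3)}] We do not prove that $(\log N)^2(\lambda-\lambda_N)$ converges. The length of a generation is fixed, so the diffusion limit with continuous resampling is not covered.
\end{itemize}
\end{Rem}

\subsection{Notations and outline of the proof}

From now on we write
\[
h:=\log N,\qquad S_n:=\log|Y_n|-\lambda n,
\]
and $d(\mu)$ is the diameter of the support of $\mu$.

The exponents have a simple heuristic explanation, which is not used in the proofs. The logarithm of the trait density looks like a Brownian motion, and sampling removes the traits at which it lies $h$ below its maximum. The population should therefore occupy a region of size $h^2$. On a cylinder of that circumference, the polymer loses a free energy of order $h^{-2}$ per unit time \cite{BD00}, and it needs a time of order $h^3$ to cross the cylinder.

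Both theorems follow from two estimates, valid for an arbitrary initial population.

\begin{Prop}\label{Prop_drift}
There exists $c_1>0$ such that, for all $N$ large enough, $\mu\in\MM_{1,N}$ and $n\geqslant0$,
\[
\E_\mu(S_n)\leqslant-\frac{c_1n}{h^2}+4h+\frac{2d(\mu)}{h}.
\]
\end{Prop}

\begin{Prop}\label{Prop_barrier}
There exists $C_2<\infty$ such that, for all $N$ large enough, $\mu\in\MM_{1,N}$ and $u\geqslant0$,
\[
\P_\mu\Big(\exists n\geqslant0,\ S_n\leqslant-\frac{C_2n}{h^2}-(1+u)h\Big)\leqslant e^{-u}.
\]
\end{Prop}

\begin{proof}[Proof of Theorem \ref{Thm_load} from Propositions \ref{Prop_drift} and \ref{Prop_barrier}]
By Theorem \ref{Thm_ergo}, $S_n/n$ converges to $\lambda_N-\lambda$ in $L^1$ and almost surely. The limit is at most $-c_1/h^2$ by the first proposition, and at least $-C_2/h^2$ by the second.
\end{proof}

\section{Proof of Proposition \ref{Prop_drift}}\label{Sec_drift}

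We first write one exact identity for each tilt $\theta$. We then compare the losses which appear in these identities, and finally combine two tilts.

\subsection{A family of identities}

For a finite positive measure $\nu$, let
\[
\Phi_\theta(\nu):=\E\log\la e^{W^\theta},\nu\ra,
\]
where the expectation is over $W$ only. Set $\bar X_1:=X_0Z_{0,1}/w_1$, so that $X_1$ is the empirical measure of an $N$-sample from $\bar X_1$. We define the \emph{sampling loss}
\[
\ell_\theta(\mu):=\E_\mu\big(\Phi_\theta(\bar X_1)-\Phi_\theta(X_1)\big).
\]
These quantities are finite. Indeed, $\bar X_1\leqslant\sum_i\delta_{x_i}Z_{0,1}/\zeta_0(x_i)$, so (P1), (P2) and \eqref{moments} show by induction that all traits are integrable. Moreover $|\Phi_\theta(\frac1N\sum_i\delta_{x_i})|\leqslant\sum_i(|\theta x_i|+|x_i|^{1/2})$, and $\Phi_\theta(\bar X_1)$ is integrable by \eqref{onestep} and \eqref{wmoments}.

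\begin{Lem}\label{Lem_identity}
For all $\theta\in\R$, $\mu\in\MM_{1,N}$ and $n\geqslant0$,
\[
\E_\mu\big(S_n+\Phi_\theta(X_n)\big)=\Phi_\theta(\mu)+\frac{\theta^2n}{2}-\sum_{k=0}^{n-1}\E_\mu\big(\ell_\theta(X_k)\big).
\]
\end{Lem}

\begin{proof}
We have $w_1\la e^{W^\theta},\bar X_1\ra=\la Z_{0,1}e^{W^\theta},\mu\ra$. By \eqref{onestep},
\[
\E_\mu\big(\log w_1+\Phi_\theta(\bar X_1)\big)=\Phi_\theta(\mu)+\lambda+\theta^2/2 .
\]
This is the case $n=1$. The general case follows from the \textsc{Markov} property.
\end{proof}

\subsection{Comparison of the sampling losses}

We shall express $\ell_\theta$ in terms of the positive decreasing function
\begin{equation}\label{psi}
\psi(s):=\log\Big(1+\frac1s\Big)-\frac1{1+s}=\int_s^{+\infty}\frac{\dd u}{u(1+u)^2},\qquad s>0 .
\end{equation}
With $p=1/(1+s)$ we have $\psi(s)=-\log(1-p)-p$. In particular,
\begin{equation}\label{psibound}
\psi(s)\leqslant(1+s)^{-2}\qquad\text{for }s\geqslant1 .
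\end{equation}
The next lemma concerns only Brownian motion. It is essential that the points $z_j$ are arbitrary. The proof is given in Appendix \ref{App_tilt}.

\begin{Lem}\label{Lem_tilt}
There exists $c_0\in(0,1]$ with the following property. Let $H\geqslant1$, $\eps\in(0,1]$, and $z_1,\dots,z_k\in\R$ with $1\leqslant k\leqslant e^H$. Set $\Sigma^\theta:=\sum_{j=1}^ke^{W^\theta(z_j)}$.
\begin{itemize}
\item[\rm\textbf{(1)}] If $|\theta|=1/H$, then $\E\psi(\Sigma^{\eps\theta})\geqslant c_0\eps\,\E\psi(\Sigma^\theta)$.
\item[\rm\textbf{(2)}] If $1/H\leqslant|\theta|\leqslant1$, then $\E\psi(\Sigma^{\eps\theta})\geqslant c_0\eps\,\E\psi(\Sigma^\theta)-CH^2\,\E\big((1+\Sigma^\theta)^{-2}\big)$.
\end{itemize}
\end{Lem}

\begin{Lem}\label{Lem_loss}
Let $N\geqslant3$ and $|\theta|=1/(4h)$. For all $\eps\in(0,1]$ and $\mu\in\MM_{1,N}$,
\[
\ell_{\eps\theta}(\mu)\geqslant c_0\eps\,\ell_\theta(\mu)-C/N .
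\]
\end{Lem}

\begin{proof}
Given $\xi$, let $y_1,y_2,\dots$ be independent with law $\bar X_1$, and independent of $W$. Write $f:=e^{W^\theta}$.

\Step{Step 1. Removing the individuals one at a time.} This step holds for every $\theta$. Let
\[
a_m:=\E\log\Big(\frac1m\sum_{i=1}^mf(y_i)\Big),\qquad m\geqslant1 .
\]
Then $a_N=\E_\mu\Phi_\theta(X_1)$ and $a_m\to\E_\mu\Phi_\theta(\bar X_1)$. In this limit, the upper bound is \textsc{Jensen}'s inequality. The lower bound follows from the law of large numbers and \textsc{Fatou}'s lemma, applied to the non-negative variables $\log(\frac1m\sum_if(y_i))-\frac1m\sum_i\log f(y_i)$.

For $m\geqslant2$, set
\[
\Sigma_m^\theta:=\sum_{j<m}e^{W^\theta(y_j)-W^\theta(y_m)},\qquad P_m:=\frac{f(y_m)}{\sum_{j\leqslant m}f(y_j)}=\frac1{1+\Sigma_m^\theta}.
\]
By exchangeability, $\E P_m=1/m$. Therefore
\[
a_m-a_{m-1}=-\E\log(1-P_m)+\log(1-1/m)=\E\psi(\Sigma_m^\theta)-\psi(m-1).
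\]
Summing over $m>N$ and using \eqref{psibound}, we obtain
\begin{equation}\label{series}
\ell_\theta(\mu)=\sum_{m>N}\E\psi(\Sigma_m^\theta)-\kappa_N,\qquad0\leqslant\kappa_N:=\sum_{m>N}\psi(m-1)\leqslant\frac1N .
\end{equation}

\Step{Step 2. A bound for large samples.} Let $\chi:=\la f^2,\bar X_1\ra/\la f,\bar X_1\ra^2$. With $\mu=\frac1N\sum_i\delta_{x_i}$,
\[
\chi=\Big(\sum_j\zeta_0(x_j)\Big)\frac{\sum_if(x_i)^2\zeta_2(x_i)}{\big(\sum_if(x_i)\zeta_1(x_i)\big)^2}\leqslant\sum_{i,j}\frac{\zeta_0(x_j)\zeta_2(x_i)}{\zeta_1(x_i)^2}.
\]
Hence $\E\chi\leqslant CN^2$ by \eqref{moments}. By exchangeability, $m\E(P_m^2)$ is the expectation of $\sum_{i\leqslant m}f(y_i)^2/(\sum_{i\leqslant m}f(y_i))^2$, a ratio which is at most $1$. By \textsc{Chebyshev}'s inequality, the event $\{\sum_{i\leqslant m}f(y_i)<m\la f,\bar X_1\ra/2\}$ has probability at most $4\E\chi/m$. Its complement also contributes at most $4\E\chi/m$ to the expectation. Thus
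\begin{equation}\label{Pm}
\E(P_m^2)\leqslant CN^2/m^2 .
\end{equation}

\Step{Step 3. Conclusion.} Condition on $(y_i)$ and apply Lemma \ref{Lem_tilt} to the points $z_j=y_j-y_m$, $j<m$, and the Brownian motion $W(y_m+\cdot)-W(y_m)$. For $m\leqslant N^4$ we use part \textbf{(1)} with $H=4h$. For $m>N^4$ we use part \textbf{(2)} with $H=\log m$. By \eqref{Pm}, the error terms sum to at most
\[
CN^2\sum_{m>N^4}\frac{(\log m)^2}{m^2}\leqslant\frac CN .
\]
The result follows from \eqref{series}, written for $\theta$ and for $\eps\theta$.
\end{proof}

\subsection{Combination of two tilts}

Fix $\theta:=1/(4h)$, $\eps:=c_0/2$ and $b:=c_0\eps=2\eps^2$, so that $b\leqslant\eps\leqslant1/2$. Define
\[
\bar\Phi_a:=\tfrac12(\Phi_a+\Phi_{-a}),\qquad\Psi:=\bar\Phi_{\eps\theta}-b\,\bar\Phi_\theta .
\]
From the identity of Lemma \ref{Lem_identity} at $\pm\eps\theta$, subtract $b$ times the identity at $\pm\theta$, and average over the sign. Lemma \ref{Lem_loss} gives
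\begin{equation}\label{combine}
(1-b)\,\E_\mu(S_n)+\E_\mu\Psi(X_n)\leqslant\Psi(\mu)-\frac{\eps^2\theta^2n}{2}+\frac{Cn}N .
\end{equation}

It remains to bound $\Psi$. For $\nu\in\MM_{1,N}$ and $0\leqslant a'\leqslant a$,
\begin{equation}\label{Phibounds}
\bar\Phi_a(\nu)\geqslant\Big(\frac{a\,d(\nu)}2-h\Big)^+,\qquad\bar\Phi_a(\nu)\leqslant\bar\Phi_{a'}(\nu)+\frac{(a-a')\,d(\nu)}2,\qquad\bar\Phi_0(\nu)\leqslant\sqrt{d(\nu)} .
\end{equation}
For the first bound, $\bar\Phi_a\geqslant0$ by \textsc{Jensen}'s inequality, and we may keep only the rightmost atom in $\Phi_a$ and the leftmost one in $\Phi_{-a}$. For the second, we bound $\pm(a-a')x$ by its maximum on the support. For the third, we bound $W$ by its maximum on the convex hull of the support.

The first two bounds give
\[
\eps\bar\Phi_\theta\leqslant\eps\bar\Phi_{\eps\theta}+(1-\eps)(\bar\Phi_{\eps\theta}+h)\leqslant\bar\Phi_{\eps\theta}+h .
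\]
Hence $\Psi\geqslant-h$ on $\MM_{1,N}$. Moreover $\Psi(\mu)\leqslant\sqrt{d(\mu)}+\theta d(\mu)/2\leqslant h+d(\mu)/h$. Inserting these bounds in \eqref{combine}, we obtain for $N$ large enough
\[
(1-b)\,\E_\mu(S_n)\leqslant2h+\frac{d(\mu)}h-\frac{\eps^2n}{64h^2}.
\]
Since $1/2\leqslant1-b\leqslant1$, this proves Proposition \ref{Prop_drift} with $c_1:=\eps^2/64$. \hfill$\square$

\section{Proof of Proposition \ref{Prop_barrier}}\label{Sec_barrier}

We show that $S_n$ is unlikely to drop by $h/2$ within a small multiple of $h^3$ generations, unless it first rises by $h/2$. We then iterate this estimate.

\subsection{Good environments}

Let $T\geqslant1$ be an integer and $\vartheta:=T^{-1/3}$. For $x\in\R$, let $\Xi_T(x)$ be the smallest $K\geqslant0$ such that, for all $k\in\{0,\dots,T\}$ and $y\in\R$,
\begin{align}
\la e^{2\vartheta|\cdot-x|},\delta_xZ_{0,k}\ra&\leqslant\exp\big(\lambda k+KT^{1/3}\big),\label{envA}\\
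Z_{k,T}1(y)&\leqslant\exp\big(\lambda(T-k)+\vartheta|y-x|+KT^{1/3}\big),\label{envB}\\
Z_{0,T}1(x)&\geqslant\exp\big(\lambda T-KT^{1/3}\big).\label{envC}
\end{align}
This variable is a function of $\xi$, and its law does not depend on $x$. The following consequence of (P3) and (P4) is proved in Appendix \ref{App_env}.

\begin{Lem}\label{Lem_env}
We have $\sup_{T\geqslant1}\P(\Xi_T(0)>K)\to0$ as $K\to+\infty$.
\end{Lem}

\subsection{A second moment estimate in a fixed environment}

Let $\mu=\frac1N\sum_i\delta_{x_i}$, and let $K$ and $T$ satisfy
\begin{equation}\label{KT}
e^{KT^{1/3}}\leqslant N^{1/20}.
\end{equation}
Let $I:=\{i:\Xi_T(x_i)\leqslant K\}$, and let $Y_k^I$ be the part of $Y_k$ carried by the descendants of the initial individuals $i\in I$. For a function $f$ with $|f|\leqslant1$, possibly depending on $\xi$, set
\[
M_k(f):=\la Z_{k,T}f,Y_k^I\ra,\qquad Q_k:=\la(Z_{k,T}1)^2,Y_k^I\ra,\qquad\sigma^+:=\inf\{k:S_k\geqslant h/2\}.
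\]
We write $\P^\xi$ and $\E^\xi$ for probability and expectation given $\xi$. Let $\mathcal G_k$ be the $\sigma$-field generated by $\xi$ and by the parents and traits in generations $0,\dots,k$.

\begin{Lem}\label{Lem_mart}
Under \eqref{KT}, we have $\E^\xi(Q_k)\leqslant N^{3/20}e^{\lambda(2T-k)}$ for $k\leqslant T$, and
\[
\E^\xi\Big(\max_{k\leqslant T,\ k<\sigma^+}|M_k(f)-M_0(f)|^2\Big)\leqslant4TN^{-7/20}e^{2\lambda T}.
\]
\end{Lem}

\begin{proof}
As in \eqref{unbiased}, $\E(Y_k^I\mid\mathcal G_{k-1})=Y_{k-1}^IZ_{k-1,k}$. The first bound then follows from \eqref{envA} and \eqref{envB}, applied to each $x_i$ with $i\in I$. It also follows that $M_k(f)$ is a $(\mathcal G_k)$-martingale.

The mass $|Y_k|$ is $\mathcal G_{k-1}$-measurable. Given $\mathcal G_{k-1}$, the variable $M_k(f)/|Y_k|$ is an average of $N$ i.i.d.\ variables, so that
\[
\mathrm{Var}\big(M_k(f)\mid\mathcal G_{k-1}\big)\leqslant\frac{|Y_k|}N\,\E(Q_k\mid\mathcal G_{k-1}).
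\]
The event $\{k<\sigma^+\}$ belongs to $\mathcal G_{k-1}$, and on this event $|Y_k|\leqslant N^{1/2}e^{\lambda k}$. We conclude by summing over $k$ and applying \textsc{Doob}'s inequality to the martingale stopped at $\sigma^+-1$.
\end{proof}

\subsection{Iteration}

By Lemma \ref{Lem_env}, we can fix $K\geqslant1$ such that $\P(\Xi_T(0)>K)\leqslant1/100$ for all $T$. Take $T:=\lfloor(h/(20K))^3\rfloor$, which satisfies \eqref{KT}. Set
\[
\sigma:=T\wedge\inf\{k:|S_k|\geqslant h/2\},\qquad D:=\{S_\sigma\leqslant-h/2\}.
\]
All the estimates below are uniform in $\mu$.

\Step{Step 1. The event $D$ is unlikely.} By \textsc{Markov}'s inequality, $\P(|I|<N/2)\leqslant1/50$. Fix an environment in which $|I|\geqslant N/2$. Then $M_0(1)\geqslant\frac12N^{-1/20}e^{\lambda T}$ by \eqref{envC}. By Lemma \ref{Lem_mart}, outside an event of $\P^\xi$-probability at most $64TN^{-1/4}+TN^{-1/10}$, we have
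\[
M_k(1)\geqslant\tfrac14N^{-1/20}e^{\lambda T}\quad\text{and}\quad Q_k\leqslant N^{1/4}e^{\lambda(2T-k)}\qquad\text{for all }1\leqslant k\leqslant T\text{ with }k<\sigma^+ .
\]
For these $k$ and for $N$ large, the \textsc{Cauchy-Schwarz} inequality gives
\[
|Y_k|\geqslant\frac{M_k(1)^2}{Q_k}\geqslant\frac1{16}N^{-7/20}e^{\lambda k}>N^{-1/2}e^{\lambda k}.
\]
Since $\sigma<\sigma^+$ on $D$, this excludes $D$. Hence $\P_\mu(D)\leqslant1/40$ for $N$ large.

\Step{Step 2. An exponential moment.} Let $R:=\exp(-S_\sigma/h-\sigma/T)$. Outside $D$, either $S_\sigma\geqslant h/2$, or $\sigma=T$ and $S_\sigma>-h/2$. In both cases $R\leqslant e^{-1/2}$.

On $D$ we have $S_\sigma\geqslant-h/2+\log w_\sigma$, because $\lambda<0$. Thus $R\leqslant e^{1/2}(\sum_{k=1}^Tw_k^{-1})^{1/h}$ on $D$. By \eqref{wmoments} and \textsc{Jensen}'s inequality, the second moment of the last factor is at most $(CT)^{2/h}$, which is less than $2$ for $N$ large. Therefore
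\[
\E_\mu(R)\leqslant e^{-1/2}+e^{1/2}(2/40)^{1/2}<1 .
\]

\Step{Step 3. Conclusion.} The time $\sigma$ is a stopping time of the \textsc{Markov} chain $(X_k,S_k)$. Let $\sigma_0:=0$, and let $\sigma_{j+1}-\sigma_j$ be the time $\sigma$ associated with $(S_{\sigma_j+k}-S_{\sigma_j})_{k\geqslant0}$. By Step 2, $\exp(-S_{\sigma_j}/h-\sigma_j/T)$ is a positive supermartingale started from $1$. With probability at least $1-e^{-u}$, we thus have $S_{\sigma_j}>-h\sigma_j/T-uh$ for all $j$. For $\sigma_j\leqslant n<\sigma_{j+1}$ we have $S_n>S_{\sigma_j}-h/2$. On the same event, it follows that $S_n>-hn/T-(1+u)h$ for all $n$. As $h/T\leqslant C_2/h^2$ for a suitable constant $C_2$, Proposition \ref{Prop_barrier} is proved. \hfill$\square$

\section{Proof of Theorem \ref{Thm_time}}\label{Sec_time}

We use the notations of Section \ref{Sec_barrier} with $\mu=\delta_0$ and $T=n$.

\subsection{Times much shorter than $(\log N)^3$}

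Take $K:=h/(20n^{1/3})$. It satisfies \eqref{KT} and tends to infinity, so $\Xi_n(0)\leqslant K$ with probability tending to $1$. Fix such an environment. Then $I=\{1,\dots,N\}$, $M_0(f)=\la f,U_n\ra$ and $M_n(f)=\la f,Y_n\ra$.

By \eqref{unbiased} and \eqref{envA}, $\P^\xi(\sigma^+\leqslant n)\leqslant nN^{-9/20}$. By \eqref{envC}, $|U_n|\geqslant N^{-1/20}e^{\lambda n}$. Lemma \ref{Lem_mart} now gives
\[
\P^\xi\big(|\la f,Y_n\ra-\la f,U_n\ra|>N^{-1/10}|U_n|\big)\leqslant nN^{-9/20}+4nN^{-1/20}\longrightarrow0 .
\]
Taking $f=1$ and $f=f_N$ proves \textbf{(1)}.

\subsection{Times much longer than $(\log N)^3$}

Write $n=Ah^3$, where $A\to+\infty$, and set $L:=A^{1/2}h$. Then $L\gg n^{1/3}\gg h$. Let $\sigma^-:=\inf\{k:S_k\leqslant-L\}$ and
\[
\mathcal E_k:=\Big\{\Xi_n(0)\,n^{1/3}\leqslant\frac L{20}\Big\}\cap\Big\{\forall j\leqslant k,\ \la e^{2\vartheta|\cdot|},Y_j\ra\leqslant e^{\lambda j+L/10}\Big\}\in\mathcal G_k .
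\]
By Lemma \ref{Lem_env}, \eqref{unbiased} and \eqref{envA}, $\P(\mathcal E_n^c)\leqslant o(1)+(n+1)e^{-L/20}\to0$.

\Step{Step 1. A loss of $L$ is not recovered.} Let $k\leqslant n$. On $\{\sigma^-=k\}\cap\mathcal E_k$, the bound \eqref{envB} and the \textsc{Cauchy-Schwarz} inequality give
\[
\E\big(|Y_n|\,\big|\,\mathcal G_k\big)=\la Z_{k,n}1,Y_k\ra\leqslant e^{\lambda(n-k)+L/20}\,|Y_k|^{1/2}\la e^{2\vartheta|\cdot|},Y_k\ra^{1/2}\leqslant e^{\lambda n-2L/5}.
\]
By \eqref{envC}, the right-hand side is at most $e^{-7L/20}|U_n|$. Summing over $k$, we get
\[
\E\Big(\frac{|Y_n|}{|U_n|}\,\mathbf 1_{\{\sigma^-\leqslant n\}\cap\mathcal E_n}\Big)\leqslant e^{-7L/20}.
\]
It remains to prove that $\mathcal B:=\{\sigma^->n\}\cap\mathcal E_n$ has vanishing probability.

\Step{Step 2. The population is narrow on $\mathcal B$.} On $\mathcal B$ we have $|S_k|\leqslant L$ for all $k\leqslant n$. Every atom $x$ of $X_k$ satisfies $e^{2\vartheta|x|}|Y_k|/N\leqslant e^{\lambda k+L/10}$, hence $2\vartheta|x|\leqslant3L$. Therefore $d(X_k)\leqslant d_*:=3A^{5/6}h^2$.

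\Step{Step 3. A narrow population loses fitness.} Let $m:=\lfloor A^{11/12}h^3\rfloor$ and $s:=m/h^2$. Then $s$ is much larger than $h$, $d_*/h$ and $L$. Let $\nu\in\MM_{1,N}$ with $d(\nu)\leqslant d_*$. For $N$ large, Propositions \ref{Prop_drift} and \ref{Prop_barrier} give
\[
\E_\nu\big((-S_m)^+\big)\geqslant c_1s/2,\qquad\E_\nu\big([(-S_m)^+]^2\big)\leqslant Cs^2 .
\]
By the \textsc{Paley-Zygmund} inequality, $\P_\nu(S_m<-2L)\geqslant\P_\nu(S_m\leqslant-c_1s/4)\geqslant c$.

On $\mathcal B$, we have $d(X_{jm})\leqslant d_*$ and $S_{(j+1)m}-S_{jm}\geqslant-2L$ for every $j<\lfloor n/m\rfloor$. The \textsc{Markov} property gives $\P(\mathcal B)\leqslant(1-c)^{\lfloor n/m\rfloor}\to0$. This proves \textbf{(2)}. \hfill$\square$

\appendix

\section{Technical lemmas}

\subsection{Proof of Lemma \ref{Lem_tilt}}\label{App_tilt}

Replacing each $z_j$ by $-z_j$ if necessary, we assume that $\theta>0$. By \eqref{psi}, $\psi(s)\leqslant4\psi(2s)$ and $|\psi'(s)|\leqslant1/s$. Considering separately $s\geqslant\eta$ and $s<\eta$, we deduce that
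\begin{equation}\label{split}
\psi(s)\leqslant4\psi(s+\eta)+\log^+(\eta/s),\qquad s,\eta>0 .
\end{equation}
We take $\eta:=\exp(-4H-\theta H^2)$ and treat the two terms separately.

For $u\geqslant0$, let $V(u):=-W(-u)$ and $V^a(u):=V(u)+au=-W^a(-u)$. The Brownian motion $V$ is independent of the restriction of $W$ to $[0,+\infty)$. On that half-line, $W^{\eps\theta}\leqslant W^\theta$.

\Step{Step 1. The logarithmic term.} We prove that, if $\theta H\geqslant1$,
\begin{equation}\label{logterm}
\E\psi(\Sigma^{\eps\theta})\geqslant c\eps\,\E\log^+(\eta/\Sigma^\theta).
\end{equation}
Let $\Gamma^a:=-\max_jW^a(z_j)$, so that $e^{-\Gamma^a}\leqslant\Sigma^a\leqslant e^{H-\Gamma^a}$. Since $\psi(s)\geqslant(\log(1/s)-1)^+$, it is sufficient to show that
\[
\E(\Gamma^{\eps\theta}-2H)^+\geqslant c\eps\,\E(\Gamma^\theta-4H-\theta H^2)^+ .
\]
We prove this inequality for any finite set of points. By Brownian scaling, which replaces $\theta$ by $\theta H$, we may assume in the rest of this step that $H=1$ and $\theta\geqslant1$.

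The inequality is clear if all $z_j$ are non-negative. Otherwise, set
\[
t:=\min\{|z_j|:z_j<0\},\qquad r:=\Big(-\max_{z_j\geqslant0}W^{\eps\theta}(z_j)-2\Big)^+\in[0,+\infty].
\]
The variable $r$ is independent of $V$, and
\begin{align*}
(\Gamma^{\eps\theta}-2)^+&\geqslant G_1:=r\wedge\Big(\inf_{u\geqslant t}V^{\eps\theta}(u)-2\Big)^+,\\
(\Gamma^\theta-4-\theta)^+&\leqslant G_2:=r\wedge\big(V(t)+\theta t-4-\theta\big)^+ .
\end{align*}
It suffices to prove $\E G_1\geqslant c\eps\,\E G_2$ for deterministic $r$.

Let $v:=V^{\eps\theta}(t)$. Given $v\geqslant4$, the infimum in $G_1$ is at least $3v/4$ with probability $1-e^{-\eps\theta v/2}\geqslant\frac13(1\wedge\eps\theta v)$, and in that case $G_1\geqslant r\wedge(v/4)$. Hence
\begin{equation}\label{G1}
\E G_1\geqslant\tfrac1{12}\,\E\big((r\wedge v)(1\wedge\eps\theta v)\mathbf 1_{\{v\geqslant4\}}\big).
\end{equation}

Suppose that $t\leqslant1$. Then \eqref{G1} gives $\E G_1\geqslant\frac\eps{12}(r\wedge1)\P(V(t)\geqslant4)$. On the other hand, $G_2\leqslant r\wedge(V(t)-4)^+$ and $\E(V(t)-4\mid V(t)\geqslant4)\leqslant t/4$. By \textsc{Jensen}'s inequality, $\E G_2\leqslant(r\wedge1)\P(V(t)\geqslant4)$.

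Suppose that $t>1$. Then $\E G_2\leqslant r\wedge(\sqrt t+\theta t)\leqslant2(r\wedge\theta t)$. The probability of the event $\{V(t)\geqslant4\sqrt t\}$ is an absolute constant. On this event $v\geqslant\max(4,\sqrt t,\eps\theta t)$, so that
\[
(r\wedge v)(1\wedge\eps\theta v)=\min(r,\ \eps\theta vr,\ v,\ \eps\theta v^2)\geqslant\eps(r\wedge\theta t).
\]
In both cases $\E G_1\geqslant c\eps\,\E G_2$, which proves \eqref{logterm}.

\Step{Step 2. Proof of (2).} We have $\psi(\eta)\leqslant\log(1+1/\eta)\leqslant6H^2$. Together with \eqref{psibound}, this gives $\psi(s+\eta)\leqslant24H^2(1+s)^{-2}$ for all $s>0$. The result follows from \eqref{split} and \eqref{logterm}.

\Step{Step 3. Proof of (1).} Here $\theta=1/H$ and $\eta=e^{-5H}$. Write
\[
\Sigma^a=\Sigma_+^a+\Lambda(V^a),\qquad\Sigma_+^a:=\sum_{z_j\geqslant0}e^{W^a(z_j)},\qquad\Lambda(\omega):=\sum_{z_j<0}e^{-\omega(|z_j|)}.
\]
Let $\mathbf P_a$ be the law of $V^a$, and let $\tau$ be the first time at which the path $\omega$ hits $7H$. Let $\Lambda_\tau\leqslant\Lambda$ be the sum restricted to $|z_j|\leqslant\tau$.

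Under $\mathbf P_{\eps\theta}$, the path stays above $6H$ after $\tau$ with probability $1-e^{-2\eps}\geqslant\eps/2$, independently of the past. On this event $\Lambda\leqslant\Lambda_\tau+ke^{-6H}\leqslant\Lambda_\tau+\eta$. The time $\tau$ is a.s.\ finite under both $\mathbf P_{\eps\theta}$ and $\mathbf P_\theta$. On the $\sigma$-field of the path stopped at $\tau$, \textsc{Girsanov}'s formula gives
\[
\frac{\dd\mathbf P_{\eps\theta}}{\dd\mathbf P_\theta}=\exp\Big(-7(1-\eps)\theta H+\tfrac12(1-\eps^2)\theta^2\tau\Big)\geqslant e^{-7}.
\]
Since $\psi$ is decreasing, we obtain for all $s\geqslant0$
\[
\mathbf E_{\eps\theta}\,\psi(s+\Lambda)\geqslant\frac\eps2\,\mathbf E_{\eps\theta}\,\psi(s+\Lambda_\tau+\eta)\geqslant\frac{\eps}{2e^7}\,\mathbf E_\theta\,\psi(s+\Lambda+\eta).
\]
We apply this with $s=\Sigma_+^\theta$, which is independent of $V$ and at least $\Sigma_+^{\eps\theta}$. This gives $\E\psi(\Sigma^{\eps\theta})\geqslant c\eps\,\E\psi(\Sigma^\theta+\eta)$. We conclude with \eqref{split} and \eqref{logterm}. \hfill$\square$

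\subsection{Proof of Lemma \ref{Lem_env}}\label{App_env}

For $a\in\R$ and $k\in\{0,\dots,T\}$, set
\[
F_a(k,x):=\log Z_{k,T}e^{W^a}(x)-\lambda(T-k)-ax .
\]

\Step{Step 1. A uniform bound on $F_a$.} By (P3), $F_0(l,x+\cdot)-F_0(l,x)$ is a two-sided Brownian motion. It is independent of $Z_{k,l}$ for $k<l$. Hence $F_0(k,x)-F_0(l,x)$ has the law of $\log Z_{0,l-k}e^W(0)-\lambda(l-k)$.

Interpolate $F_0$ linearly in time and set $\widetilde F(s,u):=T^{-1/3}F_0(Ts,T^{2/3}u)$ on $[0,1]\times\R$. Then $\widetilde F(1,0)=0$, and (P4) gives
\[
\|\widetilde F(s,u)-\widetilde F(s',u')\|_{L^8}\leqslant C\big(|s-s'|^{1/3}+|u-u'|^{1/2}\big).
\]
Since $8/3>2$, \textsc{Kolmogorov}'s criterion shows that the supremum of $|\widetilde F|^8$ over $[0,1]\times[j,j+1]$ has expectation at most $C(1+|j|)^4$. By \textsc{Markov}'s inequality and summation over $j\in\mathbb Z$, the variables $\sup_{s,u}(|\widetilde F(s,u)|-|u|/4)$ are tight in $T$.

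For $|a|\leqslant3\vartheta$, the shift and the constant in \eqref{shear} satisfy $\vartheta|a|T\leqslant3T^{1/3}$ and $a^2T\leqslant9T^{1/3}$. There is therefore a tight family $(K_T)$ of non-negative variables such that, with $B:=\exp(K_TT^{1/3})$,
\begin{equation}\label{Fbound}
|F_a(k,x)|\leqslant\vartheta|x|/4+\log B\qquad\text{for all $k$, $x$ and }a\in\{0,\pm\vartheta/2,\pm3\vartheta\}.
\end{equation}

\Step{Step 2. The three inequalities.} We have $\la Z_{k,T}e^{W^a},\delta_0Z_{0,k}\ra=Z_{0,T}e^{W^a}(0)$. Applying \eqref{Fbound} to both sides and summing over $a=\pm3\vartheta$, we get
\[
\la e^{2\vartheta|\cdot|},\delta_0Z_{0,k}\ra\leqslant2B^2e^{\lambda k}.
\]
For $k=T$, \eqref{Fbound} reads $|W(x)|\leqslant\vartheta|x|/4+\log B$. Hence $1\leqslant B(e^{W^{\vartheta/2}}+e^{W^{-\vartheta/2}})$. Applying $Z_{k,T}$ and then \eqref{Fbound}, we get
\[
Z_{k,T}1(y)\leqslant2B^2e^{\lambda(T-k)+\vartheta|y|}.
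\]
Finally, $e^{2W}\leqslant B^2e^{2\vartheta|\cdot|}$. The \textsc{Cauchy-Schwarz} inequality and the first bound of this step give
\[
B^{-2}e^{2\lambda T}\leqslant\big(Z_{0,T}e^W(0)\big)^2\leqslant Z_{0,T}1(0)\;Z_{0,T}e^{2W}(0)\leqslant2B^4e^{\lambda T}\,Z_{0,T}1(0).
\]
Thus $\Xi_T(0)\leqslant6K_T+1$, which proves the lemma. \hfill$\square$

\end{document}
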